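# The generic Diophantine exponent of linear lattice actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le k<n$. We prove that the generic exponent of approximation by $\mathrm{SL}_n(\mathbb Z)$-orbits of real $n\times k$ matrices is $(n-1)(n-k)/(nk)$. This solves a problem of Laurent in all dimensions and contains the Laurent–Nogueira conjecture. In the plane we treat every lattice of $\mathrm{SL}_2(\mathbb R)$ and prove a Khintchine theorem for every non-zero target.

## 1. Introduction

Let $\Gamma$ be a lattice in $G=\mathrm{SL}_n(\mathbb R)$, acting on $M_{n\times k}(\mathbb R)$ by left multiplication. All norms are Euclidean or operator norms. For $x,y\in M_{n\times k}(\mathbb R)$ define three exponents.

- $\mu(x,y)$ is the supremum of those $\mu$ for which $|\gamma x-y|\le\|\gamma\|^{-\mu}$ has infinitely many solutions $\gamma\in\Gamma$.
- $\hat\mu(x,y)$ is the supremum of those $\mu$ for which the system $\|\gamma\|\le T$, $|\gamma x-y|\le T^{-\mu}$ is soluble for all large $T$.
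- $1/\kappa(x,y)$ is defined like $\hat\mu$, with $\|\gamma^{-1}\|\le T$ in place of $\|\gamma\|\le T$.

If $y\notin\Gamma x$, then $\hat\mu\le\mu$.

### Previous results

For $\mathrm{SL}_2(\mathbb Z)$, Laurent and Nogueira [LN] proved that $1/3\le\hat\mu\le\mu\le1/2$ almost everywhere. They conjectured that both exponents equal $1/2$.

For a general lattice in $\mathrm{SL}_2(\mathbb R)$, Kelmer [K], improving on Maucourant and Weiss [MW], proved that $(1-2\tau)/3\le\hat\mu\le\mu\le1/2$ for every $y\ne0$ and almost every $x$. Here $\tau\in[0,\frac12)$, and $\frac14-\tau^2$ is a lower bound for the non-zero Laplace spectrum.

For $\mathrm{SL}_n(\mathbb Z)$, Laurent [L] proved that $\mu\le(n-1)(n-k)/(nk)$ almost everywhere. His Problem 3 asks for equality for every pair $(n,k)$, or at least for one pair.

For $k=1$ and $n\ge3$, Ghosh, Gorodnik and Nevo [GGN1, Proposition 4.1] proved that $n/(n-1)^2\le\kappa\le n/(n-1)$ almost everywhere. In [GGN2, §1.1] they record that the exact value for the linear action is open for every lattice and in every dimension.

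I know of no later improvement of these bounds.

### New results

**Theorem 1.** Let $1\le k<n$, and let $\Gamma$ have finite index in $\mathrm{SL}_n(\mathbb Z)$. For almost every $(x,y)$,
$$\mu(x,y)=\hat\mu(x,y)=\frac{(n-1)(n-k)}{nk}.$$
If $k=1$, then also $\kappa(x,y)=n/(n-1)^2$ almost everywhere.

**Theorem 2.** Let $\Gamma$ be any lattice in $\mathrm{SL}_2(\mathbb R)$.

(a) Let $y\in\mathbb R^2\setminus\{0\}$, and let $\psi:[1,\infty)\to(0,\infty)$ be non-increasing. The set of $x$ for which
$$|\gamma x-y|<\psi(\|\gamma\|)$$
has infinitely many solutions $\gamma\in\Gamma$ is null if $\int_1^\infty\psi^2<\infty$, and conull otherwise. In particular, $\mu(x,y)=1/2$ for almost every $x$.

(b) For almost every $y$, we have $\hat\mu(x,y)=1/2$ for almost every $x$. This holds for every $y\neq0$ if $\Gamma$ is cocompact or if $\tau=0$, as is the case for $\mathrm{SL}_2(\mathbb Z)$.

For $n\ge3$ we do not treat other lattices, nor $\kappa$ when $k\ge2$.

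### Method

The starting point is Chaika's proof of Kurzweil's theorem for interval exchanges [C]. He does not prove equidistribution at the scale of the targets. Instead, following Boshernitzan, he uses an upper bound on the number of saddle connections to show that, for most parameters, many orbit points are separated at the pigeonhole scale. Separation gives positive measure, and ergodicity gives full measure.

We use this scheme in second-moment form. A near collision $\gamma_1x\approx\gamma_2x$ produces an element $\gamma_2\gamma_1^{-1}$ that almost fixes a vector or a frame. Such elements play the role of saddle connections. We count them geometrically when $n=2$ (§3), and by characteristic polynomial when $n\ge3$ (§§4–5).

A spectral gap is used only in a last step, and its size does not affect the generic exponents. Replacing temperedness by a counting or density bound is in the spirit of Sarnak and Xue [SX]. Jana and Kamber [JK] apply that principle to a different Diophantine exponent.

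## 2. Preliminaries

Put $l=n-k$ and $\mathbf e=(e_1,\dots,e_k)$. Let
$$H=\left\{\begin{pmatrix}I_k&v\\0&C\end{pmatrix}:C\in\mathrm{SL}_l(\mathbb R)\right\}$$
be the stabiliser of $\mathbf e$. Choose smooth local sections $z\mapsto g_z$ with $g_z\mathbf e=z$. In the coordinates $g=g_zh$, Haar measure is $dz\,dh$.

The group $H$ is unimodular. Its ball $\{\|h\|\le T\}$ has volume $\ll T^{kl}T^{l(l-1)}=T^{l(n-1)}$.

**Lemma 3.** Let $y$ have rank $k$, and let $\psi$ be non-increasing with $\sum_j2^{jl(n-1)}\psi(2^j)^{nk}<\infty$. For almost every $x$, the inequality $|\gamma x-y|\le\psi(\|\gamma\|)$ has finitely many solutions. The same holds with $\|\gamma^{-1}\|$ in place of $\|\gamma\|$.

*Proof.* Write $x=g\mathbf e$ with $g$ in a fixed compact set. A solution with $2^j\le\|\gamma\|<2^{j+1}$ and $j$ large gives $\gamma g=g_zh$, where $|z-y|\le\psi(2^j)$ and $\|h\|\ll2^j$. The sets of such $g_zh$ have summable volumes, and so do their images in $\Gamma\backslash G$. Apply the Borel–Cantelli lemma. The second assertion is proved in the same way. ∎

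This gives all the upper bounds for $\mu$, $\hat\mu$ and $1/\kappa$, and the convergence half of Theorem 2(a).

For lower bounds, let $f\ge0$ be integrable on $G$. Applying Cauchy–Schwarz to $\sum_\gamma f(\gamma g)$ and unfolding gives
$$\operatorname{vol}_{\Gamma\backslash G}\big(\Gamma\{f>0\}\big)\ \ge\ \Big(\int_G f\Big)^2\Big/\sum_{\delta\in\Gamma}\int_G f(g)f(\delta g)\,dg.\tag{1}$$

## 3. The plane

Here $n=2$, and $H$ consists of the matrices $u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}$. Replacing $\Gamma$ by $g_y^{-1}\Gamma g_y$, we assume that $y=e_1$. Implied constants may depend on this lattice.

### 3.1 A count that is uniform in the cusps

Write $v\wedge w=\det(v,w)$, and suppose first that $\Gamma$ has cusps. The unipotent elements of $\Gamma$ fixing a given cusp line are the powers of a map $z\mapsto z+(v\wedge z)v$, with $v$ unique up to sign. Let $V$ be the $\Gamma$-invariant set of all these vectors $\pm v$.

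Shimizu's lemma says that $|v\wedge w|\ge1$ for $v\neq\pm w$ in $V$. Order the vectors in a half-plane by angle and add the areas of consecutive triangles. This gives
$$\#\{v\in V:|g^{-1}v|\le r\}\ll1+r^2\qquad(g\in G).\tag{2}$$

Let $v(g)\in V$ minimise $|g^{-1}v|$, and call the minimum $\alpha(g)$. By the usual cusp decomposition, $\{\Gamma g:\alpha(g)\ge1\}$ is compact.

Call $\delta\in\Gamma$ *exceptional* for $(g,g')$ if $\delta v(g)=\pm v(g')$. If $\Gamma$ is cocompact, no element is exceptional.

**Lemma 4.** Uniformly in $g,g'\in G$ and $L\ge1$, there are $O(L^2)$ non-exceptional $\delta$ with $\|g'^{-1}\delta g\|\le L$.

*Proof.* Suppose that $\Gamma g$ or $\Gamma g'$ lies in a fixed compact set. Then the points $g'^{-1}\delta g$ have disjoint right or left neighbourhoods of a fixed size. The ball of radius $2L$ has volume $O(L^2)$, which gives the bound.

So assume that $\alpha=\alpha(g)<1$ and $\alpha(g')<1$, and put $w=\delta v(g)$. Shimizu's lemma and the norm bound give
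$$1\le|g'^{-1}w|\le L\alpha.$$
For fixed $w$, the matrices $g'^{-1}\delta g$ form an arithmetic progression whose step has norm $\alpha|g'^{-1}w|\le L$. Hence there are $\ll L/(\alpha|g'^{-1}w|)$ of them. Summing over $w$ with (2) gives $O(L^2)$. ∎

When $g=g'$, the exceptional elements give at most two progressions, each with step of norm $\alpha(g)^2$. Therefore
$$N(g):=\#\{\delta:\|g^{-1}\delta g\|\le2\}\ll1+\alpha(g)^{-2}.\tag{3}$$
In the cocompact case $N(g)\ll1$.

### 3.2 The separation estimate

For $z=(r,rs)^{\mathsf T}$ take $g_z=\begin{pmatrix}r&0\\rs&1/r\end{pmatrix}$. For $\varepsilon\le1/10$ put $D_\varepsilon=\operatorname{diag}(\varepsilon^{-1/2},\varepsilon^{1/2})$ and $v=v(D_\varepsilon)$. For $0<\theta<1$ let
$$B(\varepsilon,\theta)=\{z:\ |r-1|\le\varepsilon,\ |s|\le\varepsilon,\ |v\wedge z|\ge\theta\varepsilon|v|\}.$$
The last condition is omitted if $\Gamma$ is cocompact. This set has area $4\varepsilon^2(1-O(\theta))$, and its points satisfy $|z-e_1|<2\varepsilon$.

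Let $\delta=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ map $z$ to $z'=(r',r's')^{\mathsf T}$. Then $\delta=g_{z'}u(t)g_z^{-1}$ for some $t$, and
$$b=trr',\qquad a=\frac{r'}r-bs,\qquad d=\frac r{r'}+bs',\qquad c=s'a-\frac{sr}{r'}.\tag{4}$$

**Lemma 5.** Let $\varepsilon'\le\varepsilon$, $B=B(\varepsilon,\theta)$ and $B'=B(\varepsilon',\theta)$. Then
$$\sum_{\delta\in\Gamma,\ |b|\le T}|\delta B\cap B'|\ll T\varepsilon^2\varepsilon'^2+\varepsilon\varepsilon'/\theta .$$

*Proof.* Let $Q\ge1/\varepsilon'$, $|b|\le Q$ and $\delta B\cap B'\ne\emptyset$. By (4), $|a|\ll Q\varepsilon$, $|d|\ll Q\varepsilon'$ and $|c|\ll Q\varepsilon\varepsilon'$. Thus
$$\|D_{\varepsilon'}^{-1}\delta D_\varepsilon\|\ll Q\sqrt{\varepsilon\varepsilon'}.\tag{5}$$
By Lemma 4, only $O(Q^2\varepsilon\varepsilon')$ such $\delta$ are non-exceptional for $(D_\varepsilon,D_{\varepsilon'})$.

Taking $Q=1/\varepsilon'$, we see that the non-exceptional $\delta$ with $|b|\le1/\varepsilon'$ contribute $\ll(\varepsilon/\varepsilon')|B'|\ll\varepsilon\varepsilon'$.

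For larger $|b|$, note that the linear map $z\mapsto(r,r')$ has determinant $b$. Hence
$$|\delta B\cap B'|\le4\varepsilon\varepsilon'/|b|.\tag{6}$$
The range $Q/2<|b|\le Q$ therefore contributes $\ll Q\varepsilon^2\varepsilon'^2$. Summing over dyadic $Q\le 2T$ gives the first term of the bound.

The exceptional $\delta$ form at most two cosets of the stabiliser of $v$. For fixed $z'\in B'$, the points $\delta^{-1}z'$ therefore form at most two arithmetic progressions. If one of them contains a point $z\in B$, its step has length $|v\wedge z||v|\ge\theta\varepsilon|v|^2\gg\theta\varepsilon$. So only $O(1/\theta)$ of its terms lie in $B$. Integrating over $z'$ gives $O(\varepsilon'^2/\theta)$. ∎

### 3.3 Proof of Theorem 2(a)

Assume that $\int\psi^2=\infty$, and fix a small constant $\theta$. For $C\ge1$, let $W_C$ be the set of $\Gamma g$ for which
$$|\gamma ge_1-e_1|<\psi(C\|\gamma g\|)/C$$
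has infinitely many solutions. Put
$$\varepsilon_j=\min\Big\{\frac1{10},\frac{\psi(2^{j+2}C)}{2C}\Big\},\qquad\mathcal R_j=\{g_zu(t):z\in B(\varepsilon_j,\theta),\ 2^j\le t\le2^{j+1}\}.$$
Then $\limsup_j\Gamma\mathcal R_j\subset W_C$. Also $\operatorname{vol}\mathcal R_j\asymp p_j:=2^j\varepsilon_j^2$, and $\sum p_j=\infty$.

For $i\le j$ we have $\operatorname{vol}(\delta\mathcal R_i\cap\mathcal R_j)\le2^i|\delta B(\varepsilon_i,\theta)\cap B(\varepsilon_j,\theta)|$. The left side vanishes unless $|b|\ll2^j$. Lemma 5 gives
$$\sum_\delta\operatorname{vol}(\delta\mathcal R_i\cap\mathcal R_j)\ll p_ip_j+2^{(i-j)/2}\sqrt{p_ip_j}.$$

Apply (1) to $f=\sum_{j=J}^{J'}1_{\mathcal R_j}$. The denominator is $\ll(\sum p_j)^2+\sum p_j$. Letting $J'\to\infty$ and then $J\to\infty$, we get $\operatorname{vol}W_C\ge c_0>0$, with $c_0$ independent of $C$.

The sets $W_C$ decrease as $C$ grows, so $W=\bigcap_CW_C$ has positive measure. The set $W$ is invariant under the horocycle flow, which is ergodic. Hence $W$ is conull. The arbitrary constant $C$ absorbs both the conjugation by $g_y$ and the difference between $\|\gamma g\|$ and $\|\gamma\|$. ∎

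### 3.4 Proof of Theorem 2(b)

We use the standard mixing estimate [K, §2.5]. For $0<\nu<1-2\tau$ and a smooth real $\Phi$ of compact support and integral $1$,
$$\int_{\Gamma\backslash G}\Phi(p)\Phi(pg)\,dp=\frac1{\operatorname{vol}(\Gamma\backslash G)}+O\big(\|g\|^{-\nu}\mathcal S(\Phi)^2\big).\tag{7}$$
Here $\mathcal S$ is the first-order $L^2$ Sobolev norm.

**Choice of parameters.** Fix $0<\eta<1$. Let $\varepsilon$ be a small power of $1/2$, and put $T=\varepsilon^{-2-\eta}$ and $D=D_\varepsilon$. We claim that, in each case of (b), there are $\nu$ and $\xi>0$ with
$$N(D)(\varepsilon T)^{-\nu}\ll\varepsilon^\xi.\tag{8}$$

This is clear if $\Gamma$ is cocompact. Otherwise $\alpha(D)\gg\varepsilon^{1/2}$, so $N(D)\ll1/\varepsilon$ by (3). If $\tau=0$, we may take $\nu$ with $\nu(1+\eta)>1$, and (8) follows.

In the remaining case, return for a moment to the original lattice. Let $y$ vary in a compact subset of $\mathbb R^2\setminus\{0\}$, and let $0<\beta<1/2$. If $\alpha(g_yD)<\varepsilon^\beta$, then some $v\in V$ satisfies $|v|\ll\varepsilon^{\beta-1/2}$ and $|v\wedge y|\ll\varepsilon^{\beta+1/2}$. By (2), such $y$ have measure
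$$\ll\sum_{|v|\ll\varepsilon^{\beta-1/2}}\frac{\varepsilon^{\beta+1/2}}{|v|}\ll\varepsilon^{2\beta}.$$
By Borel–Cantelli and (3), $N(D)\ll\varepsilon^{-2\beta}$ for almost every $y$. Taking $\beta=\nu/4$ gives (8).

Now set $\theta=\varepsilon^{\min(\xi/7,\eta/2)}$ and
$$\mathcal R=\{g_zu(t):z\in B(\varepsilon,\theta),\ 0\le t\le T\},\qquad K(\delta)=\operatorname{vol}(\delta\mathcal R\cap\mathcal R).$$
Then $\operatorname{vol}\mathcal R=4\varepsilon^2T(1-O(\theta))$.

**Small $b$.** By Lemma 5,
$$\sum_{|b|\le\theta T}K(\delta)\ll\theta T^2\varepsilon^4+T\varepsilon^2/\theta\ll\theta(\operatorname{vol}\mathcal R)^2.\tag{9}$$

**Large $b$.** Suppose that $|b|>\theta T$ and $K(\delta)\ne0$. Note that $\theta\ge\varepsilon$ and $\theta^2\varepsilon T\ge2$. From (4), (5) and (6) we get
$$K(\delta)\le\frac{4\varepsilon^2}{|b|}\big((1+4\theta)T-|b|\big)_+,\qquad|a|,|d|\le(1+\theta)\varepsilon|b|,\qquad\|D^{-1}\delta D\|\ll\varepsilon|b|.$$
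For a large constant $C$, define a function on $G$ by
$$K^+\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{4\varepsilon^2}{|b|}\big((1+C\theta)T-|b|\big)_+\cdot1\Big[\,|a|,|d|\le(1+C\theta)\varepsilon|b|,\ \ |b|\ge\tfrac12\theta T\Big].$$
Haar measure is $da\,db\,dd/|b|$, so $\int K^+\le(1+O(\theta))\,16\varepsilon^4T^2$.

Multiply $D^{-1}\delta D$ on both sides by elements within $\theta$ of the identity. Its entries $a,\varepsilon b,d$ then change by $O(\theta\varepsilon|b|)$. So, for all such elements $o,o'$,
$$K(\delta)\le(1+O(\theta))\,K^+(Do^{-1}D^{-1}\delta Do'D^{-1}).$$

Average this over $o$ and $o'$ against a smooth probability density $\phi$ at scale $\theta$, and sum over $\delta$. With $\Phi(\Gamma g)=\sum_\gamma\phi(D^{-1}\gamma g)$, unfolding gives
$$\sum_{|b|>\theta T}K(\delta)\le(1+O(\theta))\int_GK^+(DgD^{-1})\int_{\Gamma\backslash G}\Phi(p)\Phi(pg)\,dp\,dg.$$
At each point, at most $N(D)$ terms of $\Phi$ are non-zero. Hence $\mathcal S(\Phi)^2\ll\theta^{-5}N(D)$. On the support of the integrand, $\|g\|\ge\theta\varepsilon T/2$. By (8), the error in (7) is $O(\theta^{-6}\varepsilon^\xi)=O(\theta)$. Together with (9), this gives
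$$\sum_\delta K(\delta)\le(1+O(\theta))\frac{(\operatorname{vol}\mathcal R)^2}{\operatorname{vol}(\Gamma\backslash G)}.$$

**Conclusion.** By (1), the complement of $\Gamma\mathcal R$ has measure $O(\theta)$, which is summable over dyadic $\varepsilon$. So for almost every $g$ and all small dyadic $\varepsilon$, some $\gamma$ satisfies $|\gamma ge_1-e_1|<2\varepsilon$ and $\|\gamma\|\ll_g\varepsilon^{-2-\eta}$. Thus $\hat\mu\ge1/(2+\eta)$. Let $\eta\to0$. ∎

Since $\|\gamma^{-1}\|=\|\gamma\|$ in $\mathrm{SL}_2(\mathbb R)$, this also proves Theorem 1 for $n=2$.

## 4. Counting integer matrices

Let $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ be the singular values of $A$. Put $\omega_i(A)=\|\wedge^iA\|=\sigma_1\cdots\sigma_i$ and $\omega_0=1$. The characteristic polynomial of $A$ is $\chi_A$. In this section, implied constants depend only on $n$ and on an arbitrary $\eta>0$.

**Proposition 6.** Consider matrices $A\in M_n(\mathbb Z)$ with $\sigma_2(A)\le1/2$.

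(a) For $t\ge1$, the number with $\|A\|\le t$ and a given characteristic polynomial is $\ll t^{n-1+\eta}$.

(b) Let $q\ge1$. The number that are not nilpotent, have rank $\rho$, and satisfy $\det(I+qA)=1$ and $s_i/2<\sigma_i(A)\le s_i$ for $i\le\rho$, is
$$\ll s_1^{-1+\eta}\prod_{i=1}^\rho s_i^{\,n+\rho-2i+1}.$$

Uniformity in the polynomial is essential. Compare the conjecture for norm balls in [HOS]. The proof averages over lattices and uses the Latimer–MacDuffee correspondence between matrices and ideals.

### 4.1 Three lemmas

The first lemma is a weak form of the ideal counts of Lustig and Segal (see [Se]). We include a proof.

**Lemma 7.** Let $P\in\mathbb Z[X]$ be monic of degree $n$. Then $\sum_J[\mathbb Z[X]:J]^{-1-\eta}\ll1$, where $J$ runs over the ideals of finite index that contain $P$.

*Proof.* The sum is an Euler product, so let $J$ have $p$-power index. Put $J_i=\{F:p^iF\in J\}$, and let $f_i$ be the monic generator of its image in $\mathbb F_p[X]$. Then $f_{i+1}\mid f_i\mid\bar P$, and $f_i=1$ for large $i$. Also
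$$J_i\cap p\mathbb Z[X]=pJ_{i+1},\qquad[J_{i+1}:J_i]=p^{\deg f_i}.$$

We have $J_i=pJ_{i+1}+(F_i)$ for some lift $F_i\in J_{i+1}$ of $f_i$. Given $J_{i+1}$, the lifts of $f_i$ in it form a coset of $pJ_{i+2}$. So there are at most $[J_{i+2}:J_{i+1}]=p^{\deg f_{i+1}}$ choices for $J_i$.

A chain $(f_i)$ with $j\ge1$ non-constant terms therefore comes from at most $D/p$ ideals, where $D\ge p^j$ is their common index. There are at most $(j+1)^n$ such chains. Thus the Euler factor is at most
$$1+p^{-1}\sum_{j\ge1}(j+1)^np^{-\eta j}=1+O(p^{-1-\eta}).\qquad∎$$

Let $\mathcal L_n=\mathrm{GL}_n(\mathbb R)/\mathrm{GL}_n(\mathbb Z)$ be the space of all lattices in $\mathbb R^n$. Give it the measure induced by $d^\times g=dg/|\det g|^n$, and write $|\Lambda|$ for covolume. Unfolding gives, for $F\ge0$,
$$\int_{\mathcal L_n}\ \sum_{g\in\mathrm{GL}_n(\mathbb R),\ g\mathbb Z^n\subset\Lambda}F(g,\Lambda)\,d\Lambda=\sum_{L\supset\mathbb Z^n}\int F(g,gL)\,d^\times g,\tag{10}$$
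where $L$ runs over the lattices containing $\mathbb Z^n$.

**Lemma 8.** Let $d\ge1$, $0\le c\le d$ and $Y\ge2$. For $f\ge0$ on $(\mathbb R^d)^c$,
$$\int_{\Lambda\in\mathcal L_d,\ 1/Y\le|\Lambda|\le Y}|\Lambda|^c\sum_{\substack{v_1,\dots,v_c\in\Lambda\\ \text{independent}}}f(v_1,\dots,v_c)\,d\Lambda\ll\log Y\int f.$$

*Proof.* For $c<d$, the Siegel–Rogers mean value formula [R] says that the integrand has mean $\int f$ over the lattices of any fixed covolume. Integrating over the covolume gives the factor $\log Y$.

For $c=d$, (10) turns the left side into $\int f(g)\sum_L[L:\mathbb Z^d]^{-d}\,dg$. Here the index of $L$ lies between $|\det g|/Y$ and $Y|\det g|$. There are $O(D^d)$ lattices $L$ of index at most $D$, so the inner sum is $O(\log Y)$. ∎

For a sequence $S=(S_i)$ of positive numbers with $S_0=1$, put
$$\Delta_{n,p}(S)=\prod_{i=1}^{n-1}S_{\min(i,p)}.$$

**Lemma 9.** Let $X$ be a real matrix with $\rho$ rows. Let $0\le p\le\rho$, and suppose that $\omega_p(X)>0$.

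(i) Put $p'=\min(p+1,\rho)$. The set of $b\in\mathbb R^\rho$ with $\omega_i(X,b)\le S_i$ for all $i\le\rho$ has volume
$$\ll S_{p'}\,\Delta_{\rho,p'}(S)\big/\Delta_{\rho,p}(\omega(X)).$$

(ii) Put $c=\rho-p$, and let $d\ge\max(c,1)$ and $Y\ge2$. Suppose that $\omega_1(X),\dots,\omega_p(X)$ and $S_1,\dots,S_\rho$ lie in $[1/Y,Y]$. The set of $B\in M_{\rho\times d}(\mathbb R)$ with $\omega_i(X,B)\le S_i$ for all $i\le\rho$ has volume
$$\ll(\log Y)^{O(1)}\,\frac{\Delta_{\rho+d,\rho}(S)}{\Delta_{\rho,p}(\omega(X))}\ S_\rho^{-c}\prod_{p<i\le\rho}S_i.$$

*Proof.* (i) By the singular value decomposition, we may assume that $X$ is diagonal. For $j\le i$, the number $\omega_{j-1}(X)b_i$ is then a $j\times j$ minor of $(X,b)$. So $|b_i|\le S_j/\omega_{j-1}(X)$. Take $j=\min(i,p+1)$ and multiply over $i$.

(ii) Append the block $Y^{-C}I_\rho$ to $X$, with $C$ large. This does not decrease $\omega_i(X)$, and it preserves the upper bounds up to a factor $2$.

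Now add the columns of $B$ one at a time. All the numbers $\omega_i$, $i\le\rho$, of the intermediate matrices lie between $Y^{-O(1)}$ and $Y^{O(1)}$. Fix their dyadic sizes, in $(\log Y)^{O(1)}$ ways. Apply (i) $d$ times, with the successive parameters $p,p+1,\dots,\rho,\rho,\dots$. The factors $\Delta$ telescope, leaving at most a constant times
$$\frac{\Delta_{\rho,\rho}(S)}{\Delta_{\rho,p}(\omega(X))}\,S_{p+1}\cdots S_\rho\,S_\rho^{\,d-c}.$$
Finally, $\Delta_{\rho,\rho}(S)S_\rho^d=\Delta_{\rho+d,\rho}(S)$. ∎

### 4.2 The averaged count

Let $\mathcal L_n(Y)$ be the set of lattices whose successive minima all lie in $[1,Y]$. For a monic $P\in\mathbb Z[X]$ of degree $n$, put
$$\mathcal A(\Lambda,P)=\{A\in M_n(\mathbb R):A\Lambda\subset\Lambda,\ \chi_A=P,\ \sigma_2(A)<1\}.$$
The last condition is void if $n=1$. Let $\rho_0$ be the number of non-zero roots of $P$, with multiplicity.

**Lemma 10.** Let $Y\ge2$, $1\le t\le Y$, $\rho_0\le\rho\le n$ and $S_1,\dots,S_\rho\in[1/Y,Y]$. Then
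$$\int_{\mathcal L_n(Y)}\#\{A\in\mathcal A(\Lambda,P):\|A\|\le t\}\,d\Lambda\ll Y^\eta t^{n-1},\tag{11}$$
$$\int_{\mathcal L_n(Y)}\frac{\#\{A\in\mathcal A(\Lambda,P):\operatorname{rank}A=\rho,\ \omega_i(A)\le S_i\ (i\le\rho)\}}{|\Lambda|^{n-\rho}}\,d\Lambda\ll Y^\eta\Delta_{n,\rho}(S)\prod_{\rho_0<i\le\rho}S_i.\tag{12}$$

*Proof.* We use induction on $n$, and treat each rank $\rho$ separately in (11) as well. Note that $|\Lambda|\gg1$ on $\mathcal L_n(Y)$. Rank $0$ therefore contributes $O(\log Y)$.

**Case 1: $\rho=n$.** Here (11) follows from (12) with all $S_i=t$, so we prove (12).

*Cyclic vectors.* Suppose that an eigenvalue of $A$ has geometric multiplicity at least $2$. Then so do all its Galois conjugates, and hence they all have modulus at most $\sigma_2(A)<1$. This is impossible for a non-zero algebraic integer. So $A$ has a cyclic vector, and $\det(e,Ae,\dots,A^{n-1}e)$ is a non-zero polynomial of degree $n$ in $e$.

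Take a basis of $\Lambda$ consisting of vectors of length $O(Y)$. In this basis, every translate of the grid $\{0,\dots,n\}^n$ contains a cyclic vector. With $M=CY$ and $C$ large, there are therefore $\gg M^n/|\Lambda|$ cyclic vectors $e\in\Lambda$ with $M\le|e|\le2M$.

*Unfolding.* Let $C_P$ be the companion matrix with ones on the subdiagonal and the negated coefficients of $P$ in the first row. Then $\mathbb Z[C_P]e_1=\mathbb Z^n$. Each pair $(A,e)$ determines a unique $g$ with $A=gC_Pg^{-1}$ and $e=ge_1$. It satisfies $g\mathbb Z^n\subset\Lambda$ and $1\ll|\det g|\le Y^{O(1)}$.

By (10), the integral in (12) is
$$\ll\Big(\sum_L\frac1{[L:\mathbb Z^n]}\Big)\,M^{-n}\int_{\mathcal G}|\det g|\,d^\times g.\tag{13}$$
Here $L\supset\mathbb Z^n$ is $C_P$-stable of index at most $Y^{O(1)}$. The region $\mathcal G$ is defined by
$$M\le|ge_1|\le2M,\qquad|\det g|\gg1,\qquad\omega_i(gC_Pg^{-1})\le S_i.$$
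The dual of $L$ is a $C_P^{\mathsf T}$-stable sublattice of $\mathbb Z^n=\mathbb Z[C_P^{\mathsf T}]e_n\cong\mathbb Z[X]/(P)$. By Lemma 7, the sum in (13) is $\ll Y^\eta$.

*A change of variables.* Write $g^{-1}=ho$, where $o$ is orthogonal and $h$ is upper triangular with positive diagonal entries $\tau_j$. Up to a constant,
$$|\det g|\,d^\times g=\prod_j\tau_j^{\,j-2-n}\,dh\,do.$$
The matrix $A'=h^{-1}C_Ph$ is orthogonally conjugate to $A$. It vanishes below the subdiagonal, and its subdiagonal entries are $\beta_j=\tau_j/\tau_{j+1}$. Let $E$ consist of rows $2,\dots,n$ of $A'$.

The rows of $h$ satisfy $h_n=\tau_ne_n^{\mathsf T}$ and $h_j=h_{j+1}A'$. Thus $h_j$ is $\tau_{j+1}$ times row $j+1$ of $A'$, plus a combination of later rows. Hence $(\tau_n,E)$ are coordinates, and
$$dh=d\tau_n\prod_{j=2}^n\tau_j^{\,n-j+2}\,dE.$$
Put $r=|ge_1|=1/\tau_1$. Up to a constant, we obtain
$$|\det g|\,d^\times g=r^{n-1}dr\,\frac{dE}{\beta_1\cdots\beta_{n-1}}\,do.$$
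On $\mathcal G$ we have $\beta_j\le Y$ and $r^n\prod_j\beta_j^{n-j}=|\det g|\gg1$. So $\beta_j\ge Y^{-O(1)}$, and the variables $r,\beta_j$ contribute $\ll M^n(\log Y)^{n-1}$.

*The remaining entries.* The $(n-1)\times n$ matrix $E$ is upper triangular with diagonal $(\beta_j)$, and $\omega_i(E)\le S_i$. Let $E_j$ be its upper left $j\times j$ block for $j<n$, and put $E_n=E$. Fix the dyadic sizes of all the non-zero $\omega_i(E_j)$. There are $(\log Y)^{O(1)}$ choices, by the bounds on the $\beta_j$.

Given $E_j$, apply Lemma 9(i) with $p=\rho=j$. The $j$ free entries of column $j+1$ range over a set of volume
$$\ll\prod_{i\le j}\omega_i(E_{j+1})\Big/\prod_{i\le j-1}\omega_i(E_j).$$
The product over $j$ telescopes to $O(S_1\cdots S_{n-1})=O(\Delta_{n,n}(S))$. With (13), this proves Case 1.

**Case 2: $1\le\rho<n$.** Put $d=n-\rho$. Let $W$ be the image of $A$, and put
$$\Lambda_1=\Lambda\cap W,\qquad A_1=A|_W,\qquad p=\operatorname{rank}A_1,\qquad c=\rho-p\le d.$$
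Then $\Lambda_1\in\mathcal L_\rho(Y^2)$ and $A_1\in\mathcal A(\Lambda_1,P/X^d)$.

Take independent vectors realising the minima of $\Lambda$. Some $\rho$ of them have independent images under $A$. All the minima are at least $1$, so Minkowski's theorem gives $|\Lambda_1|\ll\omega_\rho(A)|\Lambda|$. In the setting of (12) this yields
$$|\Lambda|^{-d}\ll|\Lambda|^{-c}\ll S_\rho^c\,|\Lambda_1|^{-c}.\tag{14}$$
The same argument applied to $A_1$ gives $\omega_i(A_1)\gg1/|\Lambda_1|\ge Y^{-O(1)}$ for $i\le p$.

*Unfolding the sum over $W$.* Up to a rotation, $W=\mathbb R^\rho$ and
$$\Lambda=\begin{pmatrix}g_1&g_1Z\\0&g_2\end{pmatrix}\mathbb Z^n,\qquad g_1\in\mathcal L_\rho,\quad g_2\in\mathcal L_d,\quad Z\in[0,1]^{\rho\times d}.$$
The measure is a constant times $|\det g_1|^d|\det g_2|^{-\rho}\,dZ\,d^\times g_1\,d^\times g_2$. Moreover $|\det g_2|$ lies between $Y^{-O(1)}$ and $Y^{O(1)}$. In these coordinates
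$$A=\begin{pmatrix}A_1&B\\0&0\end{pmatrix},\qquad A_1=g_1M_1g_1^{-1},\qquad B=g_1(M_2-M_1Z)g_2^{-1},$$
where $(M_1,M_2)$ is an integer matrix of rank $\rho$.

Fix $g_1$ and $M_1$. We claim that, for every $f\ge0$,
$$\iint\sum_{M_2}f(B)\,|\det g_1|^d|\det g_2|^{-\rho}\,dZ\,d^\times g_2\ll\log Y\int f.\tag{15}$$
Choose $U\in\mathrm{GL}_\rho(\mathbb Z)$ such that the last $c$ rows of $UM_1$ vanish. Its first $p$ rows are then independent. After summing over $M_2$ and integrating over $Z$, the first $p$ rows of $U(M_2-M_1Z)$ are therefore distributed by Lebesgue measure. The last $c$ rows are independent integer vectors, by the rank condition. Lemma 8, applied to the row lattice $\mathbb Z^dg_2^{-1}$, now gives (15).

*Proof of (12).* Fix $p$ and the dyadic sizes $R_i\ll S_i$ of $\omega_i(A_1)$ for $i\le p$. There are $(\log Y)^{O(1)}$ choices. Use (14), then (15) with Lemma 9(ii), and then the inductive hypothesis for $A_1$. Up to a factor $Y^{O(\eta)}$, the contribution is at most
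$$S_\rho^c\cdot\frac{\Delta_{n,\rho}(S)}{\Delta_{\rho,p}(R)}S_\rho^{-c}\prod_{p<i\le\rho}S_i\cdot\Delta_{\rho,p}(R)\prod_{\rho_0<i\le p}R_i\ \ll\ \Delta_{n,\rho}(S)\prod_{\rho_0<i\le\rho}S_i.$$

*Proof of (11).* Fix the dyadic size $s$ of $\max(1,\|A_1\|)$. For $1\le i\le\rho$ we have $\omega_i(A_1,I_\rho)\gg s$. Since $\sigma_2(A)<1$, we also have $\omega_i(A_1,I_\rho,B)\ll t$. Lemma 9(ii), with $X=(A_1,I_\rho)$ and $p=\rho$, bounds the volume of admissible $B$ by $(\log Y)^{O(1)}t^{n-1}/s^{\rho-1}$. By induction, $A_1$ contributes $\ll Y^\eta s^{\rho-1}$. Apply (15) and sum over $s$.

As $\eta$ is arbitrary, the lemma follows. ∎

### 4.3 Proof of Proposition 6

Let $g$ vary in a small fixed neighbourhood of $2I$. Then $g\mathbb Z^n\in\mathcal L_n(3)$, and conjugation by $g$ changes singular values by a factor less than $2$. So (11) and (12) also bound the corresponding numbers of integer matrices with $\sigma_2\le1/2$. This proves (a).

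For (b), put $S_i=s_1\cdots s_i$. If any matrix is counted, then $1\le S_i\le s_1$ for $i\le\rho$. The integers $c_j=\operatorname{tr}\wedge^jA$ vanish for $j>\rho_0$ and satisfy $|c_j|\ll S_j$. The condition $\det(I+qA)=1$ reads
$$qc_1+q^2c_2+\dots+q^nc_n=0.\tag{16}$$
Thus $c_1$ is determined by the other coefficients. Since $A$ is not nilpotent, $\rho_0\ge2$.

For each $\rho_0$ there are $\ll S_2\cdots S_{\rho_0}$ possible polynomials. By (12), the total count is
$$\ll s_1^\eta\,\Delta_{n,\rho}(S)\,S_2\cdots S_\rho=s_1^{-1+\eta}\prod_{i\le\rho}s_i^{(n-i)+(\rho-i+1)}.\qquad∎$$

## 5. Proof of Theorem 1 for $n\ge3$

By Lemma 3, only the lower bounds for $\hat\mu$ and $1/\kappa$ remain. To prove them we may replace $\Gamma$ by a subgroup of finite index.

Let $T$ be a large power of $2$, and put
$$R=T^l,\qquad\varepsilon=R^{-(n-1)/(nk)}.$$
Then
$$\varepsilon^{k\rho}R^{\rho-1}=R^{\rho/n-1}\le1\qquad(1\le\rho\le n).\tag{17}$$

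### 5.1 Separation

Let $\mathcal F$ be the set of matrices $I+\xi e_n^{\mathsf T}$ with $\xi\in\mathbb Z^{n-1}\times\{0\}$ and $|\xi|\le R$. Put
$$a=\operatorname{diag}(I_k,\,TI_{l-1},\,T^{1-l})\in H.$$
Then $\|\lambda a\|\ll T$ for $\lambda\in\mathcal F$.

Fix a small neighbourhood $\mathcal O$ of the identity in $H$ whose right translates by $H(\mathbb Z)$ are disjoint. Put
$$\mathcal H=\mathcal O\mathcal F,\qquad w(h)=\frac{\operatorname{vol}(\mathcal H\cap h^{-1}\mathcal H)}{\operatorname{vol}\mathcal H}.$$
Note that $\operatorname{vol}\mathcal H\asymp R^{n-1}=\varepsilon^{-nk}$. If $w(h)\ne0$, then
$$\|h\|\ll R,\qquad\sigma_2(h)\ll1,\qquad w(h)\ll\|h\|^{1-l}.\tag{18}$$

The first two bounds hold because $h\in\mathcal O(I+\xi e_n^{\mathsf T})\mathcal O^{-1}$ with $|\xi|\le2R$. For the third, suppose that $o\in\mathcal O$, $\lambda\in\mathcal F$ and $ho\lambda\in\mathcal H$. Then $|hoe_j|\ll1$ for $k<j<n$. So each of these $l-1$ vectors $oe_j$ lies in a slab of width $O(1/\|h\|)$. The map $o\mapsto(oe_j)_{k<j<n}$ is a submersion to $(\mathbb R^n)^{l-1}$, which gives the bound.

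Fix small concentric balls $\Omega\Subset\Omega'$ about $\mathbf e$. For $y\in\Omega$ let
$$\mathcal R_y=\{g_zh:|z-y|<\varepsilon,\ h\in\mathcal H\}.$$
Then $\operatorname{vol}\mathcal R_y\asymp1$.

**Lemma 11.** For a suitable fixed $q$, every $\Gamma$ contained in the principal congruence subgroup $\Gamma(q)$, and every $\eta>0$,
$$\int_\Omega\sum_{\delta\in\Gamma}\operatorname{vol}(\mathcal R_y\cap\delta^{-1}\mathcal R_y)\,dy\ll_\eta T^\eta.$$

*Proof.* Integrating first over $y$ bounds the left side by a constant times
$$\sum_\delta\int_{z,\delta z\in\Omega',\ |\delta z-z|<2\varepsilon}w(g_{\delta z}^{-1}\delta g_z)\,dz.\tag{19}$$
By (18), every contributing $\delta$ has $\sigma_2(\delta)\le C_0$, with $C_0$ independent of $q$. Take $q\ge2(C_0+1)$. Then $\delta=I+qA$ with $A$ integral and $\sigma_2(A)\le1/2$.

The identity contributes $O(1)$. For the other terms, fix the rank $\rho\ge1$ of $A$ and the dyadic sizes $s_i$ of its non-zero singular values. Since $\omega_\rho(A)\ge1$, there are $(\log T)^{O(1)}$ choices. We have $s_1\asymp\|\delta\|\ll R$, so the weight is $w\ll s_1^{1-l}$.

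The condition $|Az|\ll\varepsilon$ has two consequences.

- It forces $s_i\ll\varepsilon$ for $i>l$, because $\sigma_k(z)\gg1$ on $\Omega'$.
- For every $j\le\rho$, it confines $z$ to a set of measure $\ll\prod_{i\le j}(\varepsilon/s_i)^k$.

By Proposition 6(a), and with $j=1$, the nilpotent $A$ contribute
$$\ll s_1^{n-1+\eta}\,(\varepsilon/s_1)^k\,s_1^{1-l}\ll R^\eta.$$

For the other $A$, put $a_i=n+\rho-2i+1$. By Proposition 6(b), they contribute
$$\ll R^\eta s_1^{-l}\prod_{i\le\min(\rho,l)}\varepsilon^ks_i^{\,a_i-k}\prod_{l<i\le\rho}s_i^{\,a_i}.$$
We estimate the factors in turn.

- The factor with $i=1$, multiplied by $s_1^{-l}$, equals $\varepsilon^ks_1^{\rho-1}$.
- For $2\le i\le\min(\rho,l)$ we have $a_i>k$ and $s_i\le1$. So the factor is at most $\varepsilon^k$.
- If $\rho>l$, then $\sum_{l<i\le\rho}a_i=k(\rho-l)$, and each $a_i$ is positive. So the last product is $\ll\varepsilon^{k(\rho-l)}$.

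The contribution is therefore $\ll R^\eta\varepsilon^{k\rho}R^{\rho-1}\le R^\eta$, by (17). As $\eta$ is arbitrary, the lemma follows. ∎

### 5.2 From separation to full measure

Replace $\Gamma$ by $\Gamma\cap\Gamma(q)$, and give $(\Gamma\backslash G)^2$ its invariant probability measure. Let $\mathcal E(T,\varepsilon)$ be the set of pairs $(\Gamma g',\Gamma g)$ such that some $f\in g'^{-1}\Gamma g$ satisfies
$$\|f\|\le T,\qquad|f\mathbf e-\mathbf e|\le\varepsilon.$$

By Lemma 11, Markov's inequality and (1), the set $\Gamma\mathcal R_ya$ has measure $\gg T^{-\eta}$ for at least half of the $y\in\Omega$. Taking $g'\in g_y\mathcal O$, we see that $\mathcal E=\mathcal E(CT,C\varepsilon)$ has measure $p\gg T^{-\eta}$ for a suitable constant $C$.

Let $G_0\cong\mathrm{SL}_2(\mathbb R)$ act on the span of $e_1,e_2$ if $k\ge2$, and on the span of $e_{n-1},e_n$ if $k=1$. Since $n\ge3$, in both cases it preserves the span of $e_1,\dots,e_k$. Its diagonal right action replaces $f$ by $b^{-1}fb$. Hence
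$$\mathcal E(T,\varepsilon)\,b\subset\mathcal E(\|b\|^2T,\|b\|^2\varepsilon)\qquad(b\in G_0).\tag{20}$$

The diagonal action of $G$ on $(\Gamma\backslash G)^2$ is ergodic, by the Howe–Moore theorem. For $n\ge3$, a unitary representation of $G$ without invariant vectors has tempered restriction to $G_0$ [HT, Chapter V]. Since $G_0$ is not amenable, the operator $\Pi$ that averages over $\{b\in G_0:\|b\|\le2\}$ has norm at most some $\lambda_0\in(0,1)$ on functions of mean zero.

Let $\mathcal E'$ be the complement of $\mathcal E(4^jCT,4^jC\varepsilon)$, and let $p'$ be its measure. By (20),
$$0=\langle\Pi^j1_{\mathcal E},1_{\mathcal E'}\rangle\ge pp'-\lambda_0^j\sqrt{pp'}.$$
So $p'\le\lambda_0^{2j}/p$. Choose $j=\lceil\eta\log T/\log(1/\lambda_0)\rceil$. Then $p'\ll T^{-\eta}$ and $4^j\ll T^{C_1\eta}$, with $C_1$ independent of $\eta$.

Apply Borel–Cantelli over dyadic $T$. For almost every pair $x=g\mathbf e$, $y=g'\mathbf e$ and all large dyadic $T$, some $\gamma\in\Gamma$ satisfies
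$$\|\gamma\|\ll_{x,y}T^{1+C_1\eta},\qquad|\gamma x-y|\ll_{x,y}T^{-l(n-1)/(nk)+C_1\eta}.$$
Letting $\eta\to0$ gives $\hat\mu\ge l(n-1)/(nk)$. This proves the first assertion of Theorem 1.

### 5.3 The exponent $\kappa$

Let $k=1$, so that $l=n-1$. Keep $R$ and $\varepsilon$, and note that $\varepsilon T\le1$. Replace $\mathcal F$ by the set of matrices
$$\lambda=(I+e_1\phi^{\mathsf T})(I+e_2\zeta^{\mathsf T}),$$
where $\phi,\zeta\in\mathbb Z^n$ satisfy
$$\phi_1=\zeta_1=\zeta_2=0,\qquad\phi_2\ge T,\qquad|\phi|\le3T,\qquad|\zeta|\le R.$$
Replace $a$ by $\operatorname{diag}(1,T^{l-1},T^{-1}I_{l-1})$. Then $\#\mathcal F\asymp R^{n-1}$ and $\|(\lambda a)^{-1}\|\ll T$.

The argument of §5.2 applies unchanged with $\|f^{-1}\|$ in place of $\|f\|$. It therefore suffices to bound (19) for the new family.

**The support of $w$.** For $\lambda,\lambda'\in\mathcal F$,
$$\lambda'\lambda^{-1}=I+e_1(\phi'-\phi)^{\mathsf T}+(e_2+\phi_2'e_1)(\zeta'-\zeta)^{\mathsf T}.$$
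Modulo the vector $e_2+\phi'_2e_1$, we have $e_1\equiv-e_2/\phi_2'$. So this matrix is a bounded matrix plus one of rank at most one.

Suppose that $w(h)\ne0$. Let $C$ be the lower right $l\times l$ block of $h$, and put $t=\|h\|$ and $s=\|C\|$. The formula above shows that
$$\sigma_2(h)\ll1,\qquad\sigma_2(C)\ll1,\qquad\|C^{-1}\|\asymp s\ll R,\qquad t\ll Ts.$$

**The weight.** We claim that $w(h)\ll s^{-l}$. Write $[v,C]=\begin{pmatrix}1&vC\\0&C\end{pmatrix}$. Haar measure on $H$ is $dv\,dC$, and
$$[v,C][v',C']=[v+v'C^{-1},CC'].$$
Let $h=[v,C]$, and suppose that $[v',C']$ and $h[v',C']$ both lie in $\mathcal H$.

Then $|v'|\ll T$ and $|v+v'C^{-1}|\ll T$. This confines $v'$ to a set of volume $\ll T^l/s$.

Next, $C'=C_oC_\zeta$, where $C_o$ is the lower block of some $o\in\mathcal O$ and $C_\zeta$ is that of $I+e_2\zeta^{\mathsf T}$. The last $l-1$ rows of $(CC')^{-1}$ are bounded, and they equal those of $C_o^{-1}C^{-1}$. The slab argument used for (18) confines $C_o$ to a set of volume $\ll s^{1-l}$.

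There are $O(R^{l-1})$ choices of $\zeta$. The total volume is thus $\ll R^ls^{-l}$, which proves the claim.

**The count.** As before, $\delta=I+qA$ with $\sigma_2(A)\le1/2$, and the identity contributes $O(1)$. Fix the rank $\rho\ge1$ and the dyadic sizes of $t$ and $s$.

The matrix $\delta$ is conjugate to $(g_z^{-1}g_{\delta z})h=(I+O(\varepsilon))h$. Hence
$$|\operatorname{tr}\wedge^j\delta|\ll s+\varepsilon t\ll s$$
for every $j$. It follows that all the coefficients $c_j=\operatorname{tr}\wedge^jA$ are $O(s)$. The admissible $z$ have measure $\ll\varepsilon^\rho/\omega_\rho(A)$, and $\omega_\rho(A)\gg1+|c_\rho|$.

If $\rho\ge2$, sum over $c_2,\dots,c_\rho$; by (16) these determine $\chi_A$. Proposition 6(a) and (17) bound the contribution by
$$T^{O(\eta)}\,s^{-l}\,t^l\,\varepsilon^\rho s^{\rho-2}\ll T^{O(\eta)}\varepsilon^\rho R^{\rho-1}\le T^{O(\eta)}.$$

If $\rho=1$, then $A$ is nilpotent by (16). The contribution is
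$$\ll T^{O(\eta)}s^{-l}\,t^l\,\varepsilon/t\ll T^{O(\eta)}\varepsilon T^{l-1}=T^{O(\eta)-1/n}.$$

So Lemma 11 holds for the new family, and §5.2 gives $1/\kappa\ge(n-1)^2/n$ almost everywhere. This completes the proof of Theorem 1. ∎
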